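\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\renewcommand\labelenumi{(\roman{enumi})}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand\G{\mathcal{G}}
\newcommand\calH{\mathcal{H}}
\newcommand\g{\mathfrak{g}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fs{\mathfrak{s}}
\newcommand\fe{\mathfrak{e}}
\newcommand\fw{\mathfrak{w}}
\newcommand\A{\mathbb{A}}
\newcommand\E{\mathbb{E}}
\newcommand\N{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\R{\mathbb{R}}
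\newcommand\Z{\mathbb{Z}}
\newcommand\one{\mathbf{1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\renewcommand{\epsilon}{\varepsilon}

\title[Convergence without Ces\`aro averages]{Convergence of random walks on finite volume homogeneous spaces without Ces\`aro averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic behavior of the $n$-step distributions of a random walk on a finite volume quotient $G/\Gamma$ of an arbitrary real Lie group. The walk is assumed to have a finite first moment and to generate, in the adjoint representation, a Zariski connected semisimple group without compact factors. From every starting point, the distributions follow a rotation on a compact abelian group and equidistribute in the fibers over it. In particular, for aperiodic walks the Ces\`aro average can be removed from the equidistribution theorem of Benoist--Quint, which answers a question of theirs. The proof extends the exponential drift argument to non-stationary sequences of measures.
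\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Consider a real Lie group $G$ with Lie algebra $\g$, a lattice $\Gamma\subset G$, and the quotient $X=G/\Gamma$ with its $G$-invariant probability measure $m_X$. A probability measure $\mu$ on $G$ drives a \emph{random walk} on $X$, which moves from $x$ to $gx$ with $g$ distributed according to $\mu$. This article is about the law $\mu^{*n}*\delta_{x_0}$ of the position at time $n$ of the walk started at $x_0\in X$.

Write $\G$ for the closed subgroup generated by $\Sigma=\supp(\mu)$ and $H$ for the Zariski closure of $\Ad(\G)$ in $\Aut(\g)$. We work under the following hypothesis.
\begin{itemize}
\item[(H)] The group $H$ is Zariski connected, semisimple and without compact factors, and $\mu$ has a finite first moment: $\int_G\log\norm{\Ad(g)}\dd\mu(g)<\infty$.
\end{itemize}
A probability measure on $X$ is \emph{homogeneous} if its stabilizer in $G$ is transitive on its support. The basic result in this setting was proved by Benoist--Quint for compactly supported $\mu$. It was extended to finite first moments by B\'enard--de Saxc\'e, using the measure classification of Eskin--Lindenstrauss~\cite{EL}.

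\begin{theorem}[{\cite{BQ3}, \cite[Theorem~C]{BS}}]\label{thm:BQ}
Assume \textup{(H)}. For every $x_0\in X$, the orbit closure $\overline{\G x_0}$ is the support of a $\G$-invariant and $\G$-ergodic homogeneous probability measure $\nu_{x_0}$, and $\frac1n\sum_{k=0}^{n-1}\mu^{*k}*\delta_{x_0}\to\nu_{x_0}$ in the weak* topology.
\end{theorem}

Benoist--Quint asked whether the average is needed \cite[Question~3]{BQintro}.

\begin{question}\label{q}
When does $\mu^{*n}*\delta_{x_0}$ itself converge to $\nu_{x_0}$?
\end{question}

Prohaska~\cite{P} gave examples in which the walk cycles through the components of the orbit closure. He also showed that a connected orbit closure admits no such finite period, and that Ces\`aro convergence then holds along all arithmetic progressions.

Non-averaged convergence has been established in a number of cases. Among them are certain unipotent walks (Breuillard~\cite{Br}), spread out walks (Prohaska~\cite{spread}), linear walks on tori (Bourgain--Furman--Lindenstrauss--Mozes~\cite{BFLM}, He--de Saxc\'e~\cite{HS}), and aperiodic walks with two convolution powers that are not mutually singular (B\'enard~\cite{B}). The closest result to ours is due to B\'enard--He~\cite{BH1,BH2}. They proved convergence to $m_X$ from every point with infinite orbit when $G$ is simple and $\mu$ is Zariski dense in $G$ with a finite exponential moment, and they record in~\cite{BH2} that the general case is open. Their method was adapted to walks by diffeomorphisms by B\'enard--Zhang~\cite{BZ}.

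We answer Question~\ref{q} under the sole hypothesis (H). Let $\G_0$ be the smallest closed normal subgroup of $\G$ containing $\Sigma^{-1}\Sigma$. It is the closure of the group of words in $\Sigma^{\pm1}$ with exponent sum zero. We call $\mu$ \emph{aperiodic} if $\G_0=\G$.

\begin{theorem}\label{thm:main}
Assume \textup{(H)}. Let $x_0\in X$, put $Y=\overline{\G x_0}$, and let $Y^*$ be the set of points whose $\G$-orbit is a dense subset of $Y$. There are a compact abelian Lie group $\A$, an element $\omega\in\A$ generating a dense subgroup, and a continuous surjection $\pi\colon Y\to\A$ with the following properties.
\begin{enumerate}
\item We have $\pi(gy)=\pi(y)+\omega$ for all $g\in\Sigma$ and $y\in Y$.
\item Each fiber $\pi^{-1}(t)$ is the support of a homogeneous probability measure $m_t$, which depends continuously on $t$. The fiber through a point $x\in Y^*$ is $\overline{\G_0x}$.
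\item For every bounded continuous function $f$ on $X$,
\[
\int f\dd(\mu^{*n}*\delta_x)-\int f\dd m_{\pi(x)+n\omega}\longrightarrow0\qquad(n\to\infty),
\]
uniformly for $x$ in compact subsets of $Y^*$. In particular, this holds for $x=x_0$.
\end{enumerate}
\end{theorem}

This is an analogue of the Kawada--It\^o theorem~\cite{KI} on compact groups. It has the following consequences.

\begin{corollary}\label{cor:main}
Assume \textup{(H)} and let $x_0\in X$.
\begin{enumerate}
\item We have $\mu^{*n}*\delta_{x_0}\to\nu_{x_0}$ if and only if $\overline{\G_0x_0}=\overline{\G x_0}$. In particular, an aperiodic walk converges from every starting point.
\item If the centralizer of $\G$ in $G$ is discrete, then $\A$ is finite. If in addition $\overline{\G x_0}$ is connected, then $\mu^{*n}*\delta_{x_0}\to\nu_{x_0}$.
\item Suppose that $G$ is connected and semisimple, with finite center and no compact factors, that $\Gamma$ is irreducible, and that $\Ad(\G)$ is Zariski dense in $\Ad(G)$. Then $\mu^{*n}*\delta_{x_0}\to m_X$ unless $\G x_0$ is finite.
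\end{enumerate}
\end{corollary}

Part (iii) extends the qualitative theorem of B\'enard--He from simple to semisimple groups and from exponential to first moments. Part (i) removes the non-singularity assumption from B\'enard's theorem. The assumption on the centralizer in (ii) cannot be dropped (Example~\ref{ex:circle}). Our proof relies on Theorem~\ref{thm:BQ} and on Ratner's theorems. Unlike~\cite{BH2}, it gives no rate of convergence.

The article is organized as follows.

In~\S\ref{sec:prelim}, we state the results we use on recurrence and random matrix products. In~\S\ref{sec:periodicity}, we construct the rotation in Theorem~\ref{thm:main}.

The main difficulty is that a limit point of $\mu^{*n}*\delta_{x_0}$ need not be stationary. It does, however, belong to a sequence $(\lambda_n)_n$ of limit points with $\lambda_n=\mu*\lambda_{n+1}$. The core of the article is a rigidity theorem for such sequences (Theorem~\ref{thm:rigidity}). In~\S\ref{sec:entrance}, we show that they have positive entropy. As in~\cite{BQ1,BH1}, this comes from the repulsion of nearby points.

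In~\S\ref{sec:drift}, we obtain unipotent invariance by a version of the exponential drift of Benoist--Quint~\cite{BQ1,BQ2}. The key observation is that the drift can be run by going $n$ steps into the past, replacing one increment, and returning to time $0$. All measures to be compared then live at the same time, so that stationarity is not needed. Replacing only one increment makes a local limit theorem unnecessary, and positive entropy takes over the role of the martingale argument in~\cite{BQ1,BQ2}. Comparing two trajectories that differ by a bounded modification is an idea from the work of Eskin--Mirzakhani~\cite{EM} and Eskin--Lindenstrauss~\cite{EL}.

In~\S\ref{sec:rigidity}, we complete the proof of rigidity using Ratner's theorems and linearization, in the spirit of~\cite{BQ1,DM}. Finally, in~\S\ref{sec:uniform} we deduce the results above, together with a uniform statement in the presence of a Lyapunov function (Corollary~\ref{cor:lyapunov}).

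\subsection*{Standing Assumptions \& Notation}
Hypothesis (H) is in force throughout, and $H$ may be trivial. Lie groups are second countable but not necessarily connected. We put $d=\dim G$ and $o=e\Gamma$, write $G^0$ for the identity component, and abbreviate $\Ad(g)u$ to $gu$. The centralizer of $\G$ in $G$ is denoted by $L$. Its Lie algebra $\fl$ is the space of $H$-fixed vectors in $\g$. Since $\G_0$ contains the commutator subgroup of $\G$, the group $\Ad(\G_0)$ is Zariski dense in $H$. Where indicated, we also assume:
\begin{itemize}
\item[(E)] We have $G=\G G^0$, and $\G$ acts ergodically on $(X,m_X)$.
\end{itemize}
In that case $X^*$ denotes the conull set of points with dense $\G$-orbit.

\section{Preliminaries}\label{sec:prelim}
We first quote the results on recurrence (\S\ref{subsec:rec}) and on linear random walks (\S\ref{subsec:linear}) that we need. In~\S\ref{subsec:local} we add two elementary lemmas on the geometry of $X$.

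\subsection{Recurrence}\label{subsec:rec}
\begin{theorem}[B\'enard--de Saxc\'e~\cite{BS}]\label{thm:BS}
Let $K\subset X$ be compact.
\begin{enumerate}
\item The measures $\mu^{*n}*\delta_x$, for $n\ge0$ and $x\in K$, form a tight family.
\item The set of $\G$-orbit closures in $X$ is a countable union of $L$-orbits.
\item Let $Y'$ be a $\G$-orbit closure with $K\cap LY'=\emptyset$, let $L_0\subset L$ be compact, and let $\epsilon>0$. Then $L_0Y'$ has an open neighborhood $O$ with $(\mu^{*n}*\delta_x)(O)<\epsilon$ for all $n\ge0$ and $x\in K$.
\item There are $s\ge1$ and a relatively compact Borel set $K'\supset K$ such that the first return time $\tau$ of the $\mu^{*s}$-walk to $K'$ satisfies $\sum_{n}\sup_{x\in K'}\mathrm{Prob}_x(\tau>n)<\infty$.
\end{enumerate}
\end{theorem}
Parts (i)--(iii) are Theorem~A, Lemma~6.1 and Theorem~B$'$ of~\cite{BS}. Part (iv), which is trivial for compact $X$, is the estimate underlying (i). Namely, it is shown in \cite[\S\S3--4]{BS} that the drift function of~\cite{BQrec} satisfies their stochastic dominance condition (SD) for a power of $\mu$. The lemma on return times in \cite[\S2.1]{BS} then gives (iv), with $K'$ a sublevel set of this function.

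\subsection{Linear Random Walks}\label{subsec:linear}
Decompose $\g=\bigoplus_{i\ge0}V_i$, where $V_0=\fl$ and the $V_i$ with $i\ge1$ are non-trivial irreducible representations of $H$. Put $\g_+=\bigoplus_{i\ge1}V_i$, and write $u_i$ and $u_+$ for the components of $u\in\g$. Fix an Iwasawa decomposition $H=\mathsf{KAU}$ and let $\mathsf P$ be the minimal parabolic subgroup containing $\mathsf{AU}$. Choose Euclidean norms on the $V_i$ for which $\mathsf K$ acts by isometries and $\mathsf A$ by symmetric operators, and set $\norm u=\max_i\norm{u_i}$.

For $g$ in $H$ or $\G$, let $\norm g_i$ be the operator norm on $V_i$, with $\norm g_0=1$. As $H$ acts on $V_i$ with determinant one, $\norm g_i\ge1$. For $g\in G$, put $N(g)=\max\{\norm{\Ad(g)},\norm{\Ad(g)^{-1}}\}$. Then $\log N$ is $\mu$-integrable.

For $i\ge1$, let $V_i^+$ be the space of $\mathsf U$-fixed vectors in $V_i$. This is the highest weight space, and $\mathsf P$ acts on it by similarities. The $\mathsf U$-fixed vectors in $\g$ form a subalgebra, and an element of the open Weyl chamber fixes $\fl$ and expands every $V_i^+$. Therefore
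\[
\fw=\bigoplus_{i\ge1}V_i^+
\]
is a subalgebra of $\g$ consisting of ad-nilpotent elements.

Let $B=\Sigma^{\N}$, with the product measure $\beta=\mu^{\otimes\N}$ and the shift $T$. For $b=(b_1,b_2,\dots)\in B$ we write $g_n=b_1\dotsm b_n$ and $g_0=e$. The following facts are due to Furstenberg, Guivarc'h--Raugi and Goldsheid--Margulis; see \cite[Chapters~4 and~10]{BQbook}.

\begin{proposition}\label{prop:matrices}
There is a Borel map $k\colon B\to\mathsf K$ with $k(b)\mathsf P=\Ad(b_1)k(Tb)\mathsf P$ almost surely, such that \textup{(i)} and \textup{(ii)} below hold for every $i\ge1$. Moreover, \textup{(iii)} holds.
\begin{enumerate}
\item Almost surely, every limit point of $g_n/\norm{g_n}_i$ in $\End(V_i)$ has image $k(b)V_i^+$.
\item For every proper subspace of $V_i$, the probability that it contains $k(b)V_i^+$ is zero.
\item In every non-trivial irreducible algebraic representation of $H$, the function $\frac1n\log(\norm{g_nw}/\norm w)$ converges in $L^1(\beta)$ to a positive constant, uniformly in $w\ne0$.
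\end{enumerate}
\end{proposition}

For every $g\in H$ there is a linear form $\psi$ of norm one on $V_i$ with $\norm{gv}\ge\norm g_i\abs{\psi(v)}$ for all $v\in V_i$. By compactness of the set of such forms, (ii) gives
\begin{equation}\label{eq:angle}
\lim_{M\to\infty}\ \sup_{g\in H}\ \beta\bigl(\{b:\norm{g|_{k(b)V_i^+}}<\norm g_i/M\}\bigr)=0.
\end{equation}

\begin{lemma}\label{lem:power}
For all large $s$, the measure $\mu^{*s}$ satisfies \textup{(H)} with the same group $H$, and there is $\delta>0$ such that
\begin{align}
\int\log\frac{\norm{aw}}{\norm w}\dd\mu^{*s}(a)&\ge5&&\text{for }w\in\g_+\setminus\{0\},\label{eq:expansion}\\
\mu^{*s}\bigl(\{a:\norm{gaw}\ge\delta\norm g_i\norm w\}\bigr)&\ge\delta&&\text{for }g\in H,\ i\ge1,\ w\in V_i.\label{eq:spanning}
\end{align}
\end{lemma}
\begin{proof}
The first claim follows from \cite[Lemma~2.6]{P}. For \eqref{eq:expansion}, apply Proposition~\ref{prop:matrices}(iii) to the largest component of $w$.

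Let $E_s\subset\End(\g)$ be the span of $\Ad(\Sigma^s)$. Its dimension is non-decreasing in $s$, so for large $s$ we have $gE_s=E_{s+1}=E_sg$ for all $g\in\Sigma$. Hence $\{h\in\G:hE_s=E_s\}$ is a closed normal subgroup of $\G$ containing $\Sigma^{-1}\Sigma$, and thus $\G_0$. By Zariski density $HE_s=E_s$, so $E_s\supset H$. By irreducibility of $V_i$, the continuous function $(\psi,w)\mapsto\int\min\{1,\abs{\psi(aw)}\}\dd\mu^{*s}(a)$ is then positive on pairs of unit vectors in $V_i^*\times V_i$. If $2\delta$ is a positive lower bound for it, \eqref{eq:spanning} follows.
\end{proof}

\subsection{Local Geometry}\label{subsec:local}
Call a norm $\abs\cdot$ on $\g$ \emph{fine} if $\abs{[u,v]}\le\kappa\abs u\abs v$ for all $u,v$, where $\kappa>0$ is a small absolute constant. We choose $\kappa$ so that, for $\abs u,\abs v\le1$, the Baker--Campbell--Hausdorff series for $\exp(u)\exp(-v)$ converges and its derivative in $u$ has norm at most $2$. As the series vanishes for $u=v$, this gives
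\begin{equation}\label{eq:BCH}
\exp(u)\exp(-v)=\exp(w)\quad\text{with}\quad\abs w\le2\abs{u-v}.
\end{equation}

\begin{lemma}\label{lem:covering}
Let $D$ be the open unit ball of a fine norm, $\nu$ a probability measure on $X$, and $0<t\le1$. For every $y\in X$,
\[
\int_{\exp(D)y}\frac{\dd\nu(x)}{\nu(\exp(tD)x)}\le(11/t)^d.
\]
\end{lemma}
\begin{proof}
Cover $D$ by at most $(11/t)^d$ Borel subsets $D'$ of diameter less than $t/2$. By \eqref{eq:BCH}, each $x\in\exp(D')y$ satisfies $\exp(tD)x\supset\exp(D')y$. So the integral over $\exp(D')y$ is at most $1$.
\end{proof}

Fix $r_0\in(0,1]$ such that $\norm\cdot/r_0$ is fine and $\exp$ is a diffeomorphism from the ball of radius $r_0$ onto its image. Let $\inj(x)$ be the infimum of $r_0$ and the norms of all $w\ne0$ with $\exp(w)x=x$. Then $\inj(gx)\ge\inj(x)/N(g)$ for all $g\in G$, so $\inj$ is bounded below on compact sets. By \eqref{eq:BCH}, the solutions of $\exp(w)x=y$ with $\norm w<r_0$ are $\frac12\inj(x)$-separated. Hence
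\begin{equation}\label{eq:count}
\#\{w\in\g:\norm w<r_0,\ \exp(w)x=y\}\le(5/\inj(x))^d.
\end{equation}

\begin{lemma}\label{lem:density}
Let $Q\subset G$ be a closed subgroup with Lie algebra $\mathfrak q$, and let $h\in G$. For $m_X$-a.e.\ $x$, every $c\in Qh$ with $cx=x$ satisfies $(\Ad(c)-1)\g\subset\mathfrak q$.
\end{lemma}
\begin{proof}
Fix $\gamma\in\Gamma$ and put $\phi(g)=g\gamma g^{-1}$. Almost every $g\in\phi^{-1}(Qh)$ is a Lebesgue density point of this set. At such a point, the differential of $\phi$ takes values in the tangent space of the submanifold $Qh$. After identifying tangent spaces with $\g$ by right translation, this differential is $1-\Ad(\phi(g))$ and the tangent space is $\mathfrak q$. The lemma follows because $\Gamma$ is countable.
\end{proof}

\section{Periodicity}\label{sec:periodicity}
We begin with an example in which convergence fails although there is no finite period (\S\ref{subsec:example}). We then construct the rotation that accounts for all behavior of this kind (\S\ref{subsec:rotation}).

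\subsection{An Example}\label{subsec:example}
\begin{example}\label{ex:circle}
Let $\Gamma_0\subset\SL_2(\R)$ be a lattice that is free on two generators $h_1,h_2$. Let $\chi\colon\Gamma_0\to\SO_3(\R)$ send both generators to the same rotation $\varrho$ of infinite order. The graph $\Gamma$ of $\chi$ is a lattice in $G=\SL_2(\R)\times\SO_3(\R)$, and $\mu=\frac12(\delta_{(h_1,e)}+\delta_{(h_2,e)})$ satisfies (H). Since $(h_i,e)o=(e,\varrho^{-1})o$, the measure $\mu^{*n}*\delta_o$ is the point mass at $(e,\varrho^{-n})o$. The orbit closure is a circle, hence connected, and the walk does not converge.
\end{example}

\subsection{The Rotation Factor}\label{subsec:rotation}
Choose a probability measure $\mu_0$ with support $\G_0$ and finite first moment. It satisfies (H), so by Theorem~\ref{thm:BQ} each $\overline{\G_0x}$ carries a homogeneous measure $\nu_x^0$.

\begin{proposition}\label{prop:rotation}
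Assume \textup{(E)}. There are $\A$, $\omega$ and $\pi$ satisfying parts \textup{(i)} and \textup{(ii)} of Theorem~\textup{\ref{thm:main}} for $Y=X$. Moreover, $m_{\pi(x)}=\nu^0_x$ for $x\in X^*$, and $\dim\A\le\dim L$.
\end{proposition}
\begin{proof}
Let $S_x$ be the identity component of the stabilizer of $\nu_x^0$, and put $Q_x=\G_0S_x$. This is an open subgroup of the stabilizer. It is therefore closed in $G$, and $Q_xx=\overline{\G_0x}$. The Lie algebra of $S_x$ is invariant under $\G_0$ and hence under $H$, which acts on it with determinant one. So $\G$ normalizes $Q_x$ and preserves its Haar measure.

Let $x\in X^*$. The volume of an orbit $Q_xy$ is the supremum of the Haar measures of the compact subsets of $Q_x$ on which $q\mapsto qy$ is injective. Injectivity on a compact set is an open condition on $y$, so this volume is lower semicontinuous in $y$. It is also $\G$-invariant, and it is finite at $x$. As $\G x$ is dense, all $Q_x$-orbits have finite volume, and so they are closed \cite[Theorem~1.13]{Rag}. For $x'\in X^*$ we deduce $Q_{x'}x'\subset Q_xx'$, whence $S_{x'}\subset S_x$. By symmetry, $S=S_x$ and $Q=Q_x$ do not depend on $x\in X^*$.

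Let $\fs$ be the Lie algebra of $S$. By Lemma~\ref{lem:density} with $h=e$, there is a point whose stabilizer in $Q$ acts trivially on $\g/\fs$. This stabilizer is a lattice in $Q$, so $Q$ acts on $\g/\fs$ through a compact group. Then $H$ preserves an inner product on $\g/\fs$. Having no compact factors, it acts trivially there. Thus $\g=\fl+\fs$.

The group $L$ preserves $X^*$, and $Q_{lx}=lQ_xl^{-1}$ for $l\in L$. So $L$ normalizes $Q$ and $S$. It follows that $G^0=L^0S$ and that $Q$ is normal in $G=\G L^0S$. All elements of $\Sigma$ have the same image $\bar g$ in $G/Q$. It commutes with the images of $\G$ and $L^0$, so it is central.

The subgroup $Q\Gamma$ is closed, and $\bar g$ has a dense orbit in $G/Q\Gamma$. By centrality, the orbit of the base point is dense as well, and $Q\Gamma$ fixes this orbit pointwise. Hence $Q\Gamma$ is normal in $G$. The Lie group $\A=G/Q\Gamma$ has finite Haar measure, so it is compact. The image $\omega$ of $\bar g$ generates a dense subgroup, so $\A$ is abelian. We have $\dim\A=\dim\g/\fs\le\dim L$.

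The fibers of the projection $\pi\colon X\to\A$ are the $Q$-orbits. Let $m_t$ be the $Q$-invariant probability measure on $\pi^{-1}(t)$. It is continuous in $t$ because $m_{\pi(hx)}=hm_{\pi(x)}$ for all $h\in G$.
\end{proof}

\section{Entrance Laws}\label{sec:entrance}
In this section we state the rigidity theorem (\S\ref{subsec:limit}) and carry out the first step of its proof, an entropy estimate (\S\ref{subsec:entropy}). The estimate needs control of cusp excursions and of pairs of nearby points, which is provided in~\S\ref{subsec:pairs}.

\subsection{Limit Measures}\label{subsec:limit}
\begin{definition}
An \emph{entrance law} is a sequence $(\lambda_n)_{n\ge0}$ of probability measures on $X$ with $\lambda_n=\mu*\lambda_{n+1}$ for all $n$. It is \emph{regular} if it is tight and every weak* limit point of $\frac1m\sum_{n<m}\lambda_n$ is absolutely continuous with respect to $m_X$.
\end{definition}
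One should think of $\lambda_n$ as the law of the walk at time $-n$. If $(\lambda_n)_n$ is regular, then so is every shift $(\lambda_{n+j})_n$, and $(\lambda_{sn})_n$ is a regular entrance law for $\mu^{*s}$.

\begin{theorem}\label{thm:rigidity}
Assume \textup{(E)} and let $(\lambda_n)_n$ be a regular entrance law. Then $g\lambda_{n+1}=\lambda_n$ for all $g\in\Sigma$ and $n\ge0$.
\end{theorem}

Until the end of~\S\ref{sec:drift}, we fix a regular entrance law and assume that $H$ is non-trivial. Condition (E) is not needed there.

The sequence $m\mapsto g_m\lambda_{n+m}$ is a measure-valued martingale on $B$. So the weak* limit $\lambda_{n,b}=\lim_mg_m\lambda_{n+m}$ exists almost surely. Its mean is $\lambda_n$, and hence it is almost surely a probability measure. We abbreviate $\lambda_{0,b}$ to $\lambda_b$ and note that $\lambda_b=g_n\lambda_{n,T^nb}$. Define probability measures on $B\times X$ by
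\[
\PP_n=\int_B\delta_b\otimes\lambda_{n,b}\dd\beta(b),\qquad\PP=\PP_0,
\]
and put $x_n=g_n^{-1}x$ for $(b,x)\in B\times X$. Under $\PP$,
\begin{equation}\label{eq:indep}
(T^nb,x_n)\text{ has law }\PP_n\text{ and is independent of }(b_1,\dots,b_n).
\end{equation}
In particular, $x_n$ has law $\lambda_n$, and $x_n,x_{n-1},\dots,x_0$ is a trajectory of the random walk.

\subsection{Cusp Excursions \& Nearby Points}\label{subsec:pairs}
\begin{lemma}\label{lem:cusp}
We have $\frac1n\log\inj(x_n)\to0$ almost surely.
\end{lemma}
\begin{proof}
Given $\epsilon>0$, choose a compact set $K$ with $\lambda_n(K)\ge1-\epsilon$ for all $n$. Take $s$ and $K'$ from Theorem~\ref{thm:BS}(iv). With probability at least $1-\epsilon$, there are infinitely many multiples $n_1<n_2<\dotsb$ of $s$ at which $x_n\in K'$.

Let $0<\theta<1$. Consider the event that $x_{sj}\in K'$ but $x_{si}\notin K'$ for all $i$ with $j-\lfloor\theta j\rfloor\le i<j$. By \eqref{eq:indep}, its probability is at most $\sup_{y\in K'}\mathrm{Prob}_y(\tau>\lfloor\theta j\rfloor)$, which is summable in $j$. By Borel--Cantelli, $n_{j+1}/n_j\to1$ almost surely on the event above. For $n_j\le n<n_{j+1}$ we have
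\[
\log\inj(x_n)\ge\log\inf_{K'}\inj-\sum_{n_j<i\le n}\log N(b_i),
\]
and the sum is $o(n)$ by the law of large numbers. Now let $\epsilon\to0$.
\end{proof}

For $\rho\ge0$ define the closed set
\[
\Delta_\rho=\{(x,\exp(w)x):x\in X,\ \norm w\le r_0,\ \norm{w_+}\le\rho\}\subset X\times X.
\]
\begin{lemma}\label{lem:diagonal}
If $\rho_m\to0$, then $\liminf_m(\lambda_m\otimes\lambda_m)(\Delta_{\rho_m})=0$.
\end{lemma}
\begin{proof}
Let $\nu$ be a limit point of $\frac1m\sum_{n<m}\lambda_n\otimes\lambda_n$. The lower limit in question is at most $\nu(\Delta_\rho)$ for every $\rho>0$, and hence at most $\nu(\Delta_0)$. So it suffices to show that $\Delta=\{(x,lx):x\in X,\ l\in L\}$ is $\nu$-null.

The probability measure $\nu$ is stationary for $\mu\otimes\mu$, and its marginals are absolutely continuous. The closed group generated by $\Sigma\times\Sigma$ contains $\G_0\times\G_0$, so $\mu\otimes\mu$ satisfies (H). By Theorem~\ref{thm:BQ} and dominated convergence, $\nu$ is an average of measures invariant under this group. In particular, it is invariant under $\{e\}\times\G_0$.

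Suppose that $h\in\G$ and that $\{x:hx\in Lx\}$ has positive Haar measure. By Lemma~\ref{lem:density}, there is $l\in L$ such that $lh$ acts trivially on $\g/\fl\cong\g_+$. As $\Ad(l)$ commutes with $H$, it follows that $\Ad(h)$ lies in the finite center of $H$.

Now choose $h_1,h_2,\dots\in\G_0$ whose images in $H$ are distinct modulo the center. If $(x,y)$ lies in both $(e,h_i)\Delta$ and $(e,h_j)\Delta$, then $h_j^{-1}h_ix\in Lx$. The sets $(e,h_i)\Delta$ therefore have pairwise $\nu$-null intersections. They all have measure $\nu(\Delta)$, which must thus be zero.
\end{proof}

\subsection{Positive Entropy}\label{subsec:entropy}
Consider the backward Bowen balls
\[
\mathcal B_n(b)=\{u\in\g:\norm{g_j^{-1}u}<r_0\text{ for }0\le j\le n\}.
\]
\begin{proposition}\label{prop:entropy}
Suppose that \eqref{eq:expansion} holds with $s=1$. There is $c>0$ such that for $\PP$-a.e.\ $(b,x)$ we have $\lambda_b(\exp(\mathcal B_n(b))x)\le e^{-cn}$ for all large $n$.
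\end{proposition}
\begin{proof}
Choose $M$ with $\int_{\{N>M\}}\log N\dd\mu<1$, and let $\mathcal T_j$ be the event
\[
\sum_{i\le j}\one_{\{N(b_i)>M\}}\log N(b_i)\le j.
\]
Almost surely, $\mathcal T_j$ holds for all large $j$.

For $w\in\g_+\setminus\{0\}$, write $\log(\norm{g_jw}/\norm w)$ as the sum of the $j$ increments obtained by applying $b_j,\dots,b_1$ in turn. Replace by $0$ those increments for which $N(b_i)>M$. The truncated increments are bounded by $\log M$, and by \eqref{eq:expansion} their conditional means are at least $4$. By Azuma's inequality, their sum exceeds $3j$ outside an event of probability $e^{-c_1j}$, where $c_1>0$ depends only on $M$. On $\mathcal T_j$, the truncation changes the sum by at most $j$. Therefore
\begin{equation}\label{eq:LD}
\beta\bigl(\mathcal T_j\cap\{\norm{g_jw}\le e^{2j}\norm w\}\bigr)\le e^{-c_1j}.
\end{equation}

Let $\mathcal E_n$ be the event that, for all $j\ge n$, both $\mathcal T_j$ and $\inj(x_j)\ge e^{-c_1j/(2d)}$ hold. By Lemma~\ref{lem:cusp}, these events increase to a conull set.

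Fix $m>n\ge\max\{1,\log M\}$. Let $y_m$ have law $\lambda_m$ and be independent of $(b,x)$, and put $y_j=b_{j+1}\dotsm b_my_m$ for $0\le j<m$. Given $(b,x)$, the point $y_0$ has law $g_m\lambda_m$. By \eqref{eq:indep}, the pair $(x_j,y_j)$ is independent of $(b_1,\dots,b_j)$, and $(x_m,y_m)$ has law $\lambda_m\otimes\lambda_m$.

Suppose that $\mathcal E_n$ holds and that $y_0=\exp(u)x$ with $u\in\mathcal B_n(b)$. Let $j\in[n,m]$ be maximal with $u\in\mathcal B_j(b)$, and put $w=g_j^{-1}u$. Then $y_j=\exp(w)x_j$ and $\norm w<r_0$. If $j<m$, then $\norm{b_{j+1}^{-1}w_+}\ge r_0$, because the $\fl$-component does not move. Since $\mathcal T_{j+1}$ gives $N(b_{j+1})\le e^{2j}$, we obtain $\norm{w_+}\ge r_0e^{-2j}$. If $j=m$, then either the same bound holds or $(x_m,y_m)\in\Delta_{e^{-2m}}$. Whenever this bound holds, we have
\[
w_+\ne0\qquad\text{and}\qquad\norm{g_jw_+}=\norm{u_+}<r_0\le e^{2j}\norm{w_+}.
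\]
Given $(x_j,y_j)$, there are at most $5^de^{c_1j/2}$ possibilities for $w$, by \eqref{eq:count}. Applying \eqref{eq:LD} to each of them and summing over $j$, we find
\[
\E\bigl[\one_{\mathcal E_n}\cdot(g_m\lambda_m)(\exp(\mathcal B_n(b))x)\bigr]\le5^d\sum_{j\ge n}e^{-c_1j/2}+(\lambda_m\otimes\lambda_m)(\Delta_{e^{-2m}}).
\]
The set $\exp(\mathcal B_n(b))x$ is open, and $g_m\lambda_m\to\lambda_b$. So Fatou's lemma and Lemma~\ref{lem:diagonal} give
\[
\E\bigl[\one_{\mathcal E_n}\cdot\lambda_b(\exp(\mathcal B_n(b))x)\bigr]=O(e^{-c_1n/2}).
\]
Markov's inequality and Borel--Cantelli yield the claim with $c=c_1/4$.
\end{proof}

\section{Exponential Drift}\label{sec:drift}
The aim of this section is to show that the measures $\lambda_b$ are built from measures with unipotent invariance. We formulate this in terms of leafwise measures in~\S\ref{subsec:leafwise}. In~\S\ref{subsec:choice} we use entropy to select pairs of points, and in~\S\ref{subsec:resampling} we make these pairs drift apart.

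\subsection{Leafwise Measures}\label{subsec:leafwise}
Let $W$ be the simply connected nilpotent group with Lie algebra $\fw$, identified with $\fw$ by the exponential map. We write $R_v$ for right translation by $v\in W$, and $\propto$ for proportionality of measures. The formula
\[
v\cdot(b,x)=(b,\exp(k(b)v)x)
\]
defines a Borel action of $W$ on $B\times X$ with discrete stabilizers.

Let $\sigma_n(b,x)$ be the leafwise measures of $\PP_n$ for this action, and put $\sigma=\sigma_0$. We recall their properties from \cite[\S4.1]{BQ1}. They are Radon measures on $W$ whose support contains the identity, and they are unique almost everywhere up to scalars. In a flow box for the action, the conditional measure of $\lambda_{n,b}$ on the plaque through $x$ is proportional to the image of the restriction of $\sigma_n(b,x)$. Finally, there is a conull set such that
\begin{equation}\label{eq:compat}
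\sigma(b,x)\propto(R_v)_*\sigma(v\cdot(b,x))
\end{equation}
whenever it contains both $(b,x)$ and $v\cdot(b,x)$. We normalize leafwise measures by prescribing the integral of a fixed non-negative function in $C_c(W)$ that is positive at the identity. They then take values in the Polish space of Radon measures on $W$.

The element $k(b)^{-1}\Ad(g_n)k(T^nb)$ lies in $\mathsf P$. Its restriction $\theta_n(b)$ to $\fw$ is an automorphism of $W$, which acts on $V_i^+$ as a similarity of ratio $\norm{g_n|_{k(T^nb)V_i^+}}$. Since $\lambda_b=g_n\lambda_{n,T^nb}$, uniqueness of leafwise measures gives
\begin{equation}\label{eq:equivariance}
\sigma(b,x)\propto\theta_n(b)_*\sigma_n(T^nb,x_n)\qquad\PP\text{-almost surely}.
\end{equation}

Let $W_n(b,x)$ be the identity component of the closed subgroup
\[
\{v\in W:(R_v)_*\sigma_n(b,x)\propto\sigma_n(b,x)\},
\]
and put $\fe_n(b,x)=k(b)W_n(b,x)$. This is a subalgebra of $\g$ consisting of ad-nilpotent elements. By \eqref{eq:equivariance},
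\begin{equation}\label{eq:e}
\fe_0(b,x)=g_n\fe_n(T^nb,x_n)\qquad\PP\text{-almost surely}.
\end{equation}

The next lemma is a variant of a standard fact; compare \cite[\S4]{BQ1}.

\begin{lemma}\label{lem:invariance}
For $\beta$-a.e.\ $b$, the conditional measures of $\lambda_{n,b}$ with respect to the map $x\mapsto\fe_n(b,x)$ are invariant under the corresponding groups $\exp(\fe_n(b,x))$.
\end{lemma}
\begin{proof}
We may take $n=0$. Fix $b$, and write $\sigma_x$ and $W_x$ for $\sigma(b,x)$ and $W_0(b,x)$. Define the character $\chi_x$ of $W_x$ by $(R_v)_*\sigma_x=\chi_x(v)\sigma_x$, and put $\zeta(x)=(W_x,\chi_x)$. On the conull set where \eqref{eq:compat} holds, $\zeta(w\cdot x)$ is the conjugate of $\zeta(x)$ by $w$. This conjugate depends only on the coset $wW_x$.

The measure $\sigma_x$ is an integral, over the cosets $wW_x$, of the images of $\chi_x(v)^{-1}\dd v$ under $v\mapsto wv$. Left translation by $wvw^{-1}$, for $v\in W_x$, multiplies such an image by $\chi_x(v)$. Differentiate this relation and integrate over cosets and plaques. For every smooth function $\phi$ with compact support in a flow box, we obtain
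\[
\int\Bigl(\partial_{u(x)}\phi(x)-\mathrm d\chi_x(u(x))\,\phi(x)\Bigr)\dd\lambda_b(x)=0.
\]
Here $u(x)\in\operatorname{Lie}(W_x)$ is any Borel function of $\zeta(x)$ for which $u(x)$ and $\mathrm d\chi_x(u(x))$ are bounded. By a partition of unity, the identity holds for all $\phi\in C_c^\infty(X)$.

We may multiply $u$ by any bounded Borel function of $\zeta$. So the same identity holds for almost every conditional measure of $\lambda_b$ with respect to $\zeta$. Integrating along one-parameter subgroups, we see that each $v\in W_x$ multiplies this conditional measure by $\chi_x(v)$. As it is a probability measure, $\chi_x$ is trivial and the measure is invariant.
\end{proof}

The main result of this section is the following.

\begin{proposition}\label{prop:drift}
We have $\fe_0(b,x)\ne0$ for $\PP$-a.e.\ $(b,x)$.
\end{proposition}

The subalgebra $\fe_0(b,x)$ depends only on $\lambda_b$, $k(b)\fw$ and $x$. Neither $\lambda_b$ nor $k(b)\fw$ changes if we group the $b_i$ into blocks of length $s$ and pass to the entrance law $(\lambda_{sn})_n$ for $\mu^{*s}$. By Lemma~\ref{lem:power}, we may therefore assume for the rest of this section that \eqref{eq:expansion} and \eqref{eq:spanning} hold with $s=1$.

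\subsection{Choosing Pairs of Points}\label{subsec:choice}
For $g\in\G$, define a norm on $\g$ by
\[
\abs u_g=\max_{i\ge0}\ \norm g_i\,\norm{g^{-1}u_i}.
\]
It measures how large $u$ can become if one undoes $g$ and then applies an element of the same size. Clearly
\begin{equation}\label{eq:norms}
\abs u_g\ge\max\{\norm u,\norm{g^{-1}u}\}\qquad\text{and}\qquad\abs u_{ga}\le N(a)^2\abs u_g\quad(a\in\G).
\end{equation}
If $[V_i,V_j]$ has a non-zero component in $V_l$ with $l\ge1$, then $V_l$ embeds in $V_i\otimes V_j$. In that case $\norm g_l$ is at most a constant times $\norm g_i\norm g_j$, and for $l=0$ this bound is trivial. Hence there is a constant $C_0$, independent of $g$, with
\begin{equation}\label{eq:bracket}
\abs{[u,v]}_g\le C_0\abs u_g\abs v_g.
\end{equation}
Put $r_1=\min\{r_0,\kappa/C_0\}$.

\begin{lemma}\label{lem:pairs}
Let $F\subset B\times X$ satisfy $\PP(F)>0$. There is $q>0$ with the following property. For all $0<\eta<r\le r_1$, there are arbitrarily large $n$ and random triples $(b,x,y)\in B\times X\times X$ such that:
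\begin{enumerate}
\item the law of $(b,x)$ is $\PP$, and the law of $(b,y)$ is at most $11^d\,\PP$;
\item with probability at least $q$, we have $(b,x)\in F$ and $y=\exp(u)x$ for some $u$ with $\norm u<\eta$ and $r\le\abs u_{g_n}\le N(b_n)^2r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let
\[
D_n=D_n(b)=\{u\in\g:\norm u<\eta,\ \abs u_{g_j}<r\text{ for }0\le j\le n\}.
\]
By \eqref{eq:bracket}, this is the unit ball of a fine norm. By \eqref{eq:norms}, we have $D_n\subset\mathcal B_n(b)$ and $N(b_n)^{-2}D_{n-1}\subset D_n\subset D_{n-1}$. The random variables
\[
J_n=\log\frac{\lambda_b(\exp(D_{n-1})x)}{\lambda_b(\exp(D_n)x)}\ge0
\]
are finite almost surely. Their sum telescopes, so Proposition~\ref{prop:entropy} gives $\liminf_m\frac1m\sum_{n=1}^mJ_n\ge c$ almost surely. By Fatou's lemma,
\begin{equation}\label{eq:increment}
\E[\one_FJ_n]\ge c\,\PP(F)/2\qquad\text{for infinitely many }n.
\end{equation}

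By Fubini's theorem and Lemma~\ref{lem:covering} with $t=N(b_n)^{-2}$,
\[
\E[e^{J_n}\mid b]=\int_X\int_{\exp(D_{n-1})y}\frac{\dd\lambda_b(x)}{\lambda_b(\exp(D_n)x)}\dd\lambda_b(y)\le(11N(b_n)^2)^d.
\]
Thus $J_n\le d\log(11N(b_n)^2)+\log\Xi$ for a positive random variable $\Xi$ with $\E[\Xi]\le1$. As $\log N$ is $\mu$-integrable, there is $M_1$, independent of $n$, $\eta$ and $r$, with $\E[\max\{J_n-M_1,0\}]\le c\,\PP(F)/4$. We have $1-e^{-J}\ge\min\{J,M_1\}/(1+M_1)$ for $J\ge0$. So for every $n$ as in \eqref{eq:increment},
\[
\E\bigl[\one_F(1-e^{-J_n})\bigr]\ge q\coloneqq\frac{c\,\PP(F)}{4(1+M_1)}.
\]

For such an $n$, draw $(b,x)$ according to $\PP$, and then draw $y$ according to the normalized restriction of $\lambda_b$ to $\exp(D_{n-1})x$. Part (i) is Lemma~\ref{lem:covering} with $t=1$. The conditional probability that $y\notin\exp(D_n)x$ is $1-e^{-J_n}$. In that event $y=\exp(u)x$ with $u\in D_{n-1}\setminus D_n$, which gives (ii).
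\end{proof}

\subsection{Replacing One Increment}\label{subsec:resampling}
\begin{proof}[Proof of Proposition~\textup{\ref{prop:drift}}]
Suppose that the proposition is false. Then there are $\rho>0$ and a Borel set $F$ with $\PP(F)>0$ such that, for all $(b,x)\in F$,
\begin{equation}\label{eq:F}
(R_v)_*\sigma(b,x)\not\propto\sigma(b,x)\qquad\text{whenever }0<\norm v\le\rho.
\end{equation}
Take $q$ from Lemma~\ref{lem:pairs} and $\delta$ from \eqref{eq:spanning}.

\emph{Step 1: The modified trajectories.}
Let $n$ and $(b,x,y)$ be as in Lemma~\ref{lem:pairs}, for parameters $\eta<r$ to be specified. Let $a$ be an independent random element with law $\mu$. Denote by $b'$ the sequence obtained from $b$ by replacing $b_n$ with $a$, and put
\[
g_n'=g_{n-1}a,\qquad x'=g_n'g_n^{-1}x,\qquad y'=g_n'g_n^{-1}y.
\]
By \eqref{eq:indep}, the map $(b,x,a)\mapsto(b',x')$ sends $\PP\otimes\mu$ to $\PP$. So $(b',x')$ has law $\PP$, and the law of $(b',y')$ is at most $11^d\,\PP$. Since $T^nb'=T^nb$, relation \eqref{eq:equivariance} shows that almost surely
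\begin{equation}\label{eq:same_z}
\sigma(b',x')\propto z_*\sigma(b,x)\qquad\text{and}\qquad\sigma(b',y')\propto z_*\sigma(b,y),
\end{equation}
with the same automorphism $z=\theta_n(b')\theta_n(b)^{-1}$.

On the event in Lemma~\ref{lem:pairs}(ii), choose $u$ measurably and put $w=g_n^{-1}u$ and $u'=g_n'w$. Then $y'=\exp(u')x'$. There is an index $i$ with $\norm{g_n}_i\norm{w_i}\ge r$, and $i\ne0$ because $\eta<r$. By \eqref{eq:spanning}, with conditional probability at least $\delta$ we have
\begin{equation}\label{eq:lower}
\norm{u'}\ge\norm{g_{n-1}aw_i}\ge\delta\norm{g_{n-1}}_i\norm{w_i}\ge\delta r/N(b_n).
\end{equation}
Let $\mathcal E$ be the event that both Lemma~\ref{lem:pairs}(ii) and \eqref{eq:lower} hold. Its probability is at least $q\delta$.

\emph{Step 2: The choice of constants.}
The sequence $T^nb$ is independent of $g_n$ and $g_n'$. So by \eqref{eq:angle} there is $M\ge1$, independent of $n$, $\eta$ and $r$, such that outside an event of probability $q\delta/4$ we have $N(a),N(b_n)\le M$ and
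\begin{equation}\label{eq:good}
\norm{g_n|_{k(T^nb)V_i^+}}\ge\norm{g_n}_i/M,\qquad\norm{g_n'|_{k(T^nb)V_i^+}}\ge\norm{g_n'}_i/M\qquad(i\ge1).
\end{equation}
We now fix $r=\min\{r_1,\rho M^{-7}\}$.

By Lusin's theorem, there is a compact set $\mathcal C\subset B\times X$ on which $k$, $\sigma$ and $\one_F$ are continuous and \eqref{eq:compat} holds, and which satisfies $(2+2\cdot11^d)(1-\PP(\mathcal C))<q\delta/4$. Outside an event of probability $q\delta/4$, it contains all of $(b,x)$, $(b,y)$, $(b',x')$ and $(b',y')$.

Finally, let $\eta\in(0,r)$ be arbitrary. By Proposition~\ref{prop:matrices}(i), we may choose $n$ so large that, outside an event of probability $q\delta/4$,
\begin{equation}\label{eq:direction}
\dist\bigl(g_n'v,k(b')V_i^+\bigr)\le\eta\norm{g_n'}_i\norm v\qquad(i\ge1,\ v\in V_i).
\end{equation}
For every $\eta$ there is therefore an outcome in $\mathcal E$ that satisfies \eqref{eq:same_z} and avoids the three exceptional events.

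\emph{Step 3: Passing to the limit.}
For such an outcome, $\norm{g_n'}_i/\norm{g_n}_i$ lies between $M^{-2}$ and $M^2$. Together with \eqref{eq:good}, this gives $\norm{z^{\pm1}}\le M^3$. It also gives $\norm{g_n'}_i\norm{w_i}\le M^4r$ for all $i$. Combining this with \eqref{eq:lower}, \eqref{eq:direction} and $\norm{u_0'}=\norm{u_0}<\eta$, we get
\[
\delta r/M\le\norm{u'}\le M^4r\qquad\text{and}\qquad\dist(u',k(b')\fw)\le\eta\max\{1,M^4r\}.
\]

Let $\eta\to0$ along a sequence for which the four points of $\mathcal C$, the automorphism $z$ and the vector $u'$ all converge, and keep the same letters for the limits. Since $\norm u<\eta$, the limits of $(b,x)$ and $(b,y)$ coincide, and this point lies in $F$. Moreover, $(b',y')=v\cdot(b',x')$ for some $v\in W$ with $0<\norm v\le M^4r$. By continuity of $\sigma$ on $\mathcal C$, the relations \eqref{eq:same_z} become
\[
\sigma(b',x')\propto z_*\sigma(b,x)\propto\sigma(b',y').
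\]
On the other hand, $\sigma(b',x')\propto(R_v)_*\sigma(b',y')$ by \eqref{eq:compat}. Hence
\[
(R_{z^{-1}v})_*\sigma(b,x)\propto\sigma(b,x),\qquad0<\norm{z^{-1}v}\le M^7r\le\rho.
\]
This contradicts \eqref{eq:F}.
\end{proof}

\section{Rigidity}\label{sec:rigidity}
We now prove Theorem~\ref{thm:rigidity}. After recalling some facts on unipotent flows (\S\ref{subsec:unipotent}), we show that the invariance found in~\S\ref{sec:drift} comes from normal subgroups. This allows an induction on the dimension (\S\ref{subsec:induction}).

\subsection{Unipotent Orbit Closures}\label{subsec:unipotent}
The results quoted here are stated in the literature for connected groups, and we apply them to $G^0/(\Gamma\cap G^0)$. Give $X$ the Riemannian metric induced by a right-invariant metric on $G$.

Let $v\in\g\setminus\{0\}$ be ad-nilpotent. By Ratner's theorem~\cite{R2}, there is a closed connected subgroup $S_v\supset\exp(\R v)$ such that $S_vo$ is closed and of finite volume, and such that the trajectory $\exp(tv)o$ is equidistributed in $S_vo$. Let $\calH$ be the set of all the groups $S_v$. For $S\in\calH$ with Lie algebra $\fs$, let $\pm p_S\in\bigwedge^{\dim S}\fs$ be the vectors whose norm is the Riemannian volume of $So$. For every $h\in G$, the volume of $hSo$ is then $\norm{hp_S}$. In particular, $\gamma p_S=\pm p_{\gamma S\gamma^{-1}}$ for $\gamma\in\Gamma$.

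The following finiteness statement is a form of the discreteness theorem of Dani--Margulis~\cite{DM}.

\begin{lemma}\label{lem:finite}
For every $R>0$, only finitely many $S\in\calH$ satisfy $\norm{p_S}\le R$.
\end{lemma}
\begin{proof}
Otherwise there are distinct $S_j\in\calH$, all of the same dimension $d'$ and with $\norm{p_{S_j}}\le R$, such that the invariant probability measures $\nu_j$ on $S_jo$ converge to a measure $\nu$. The volume bound implies that $\nu$ gives mass at least a constant times $t^{d'}$ to the ball of small radius $t$ around $o$. In particular, $o\in\supp(\nu)$.

By the theorem of Mozes--Shah \cite[Theorem~1.1 and its corollaries]{MS}, the non-zero limit $\nu$ is a homogeneous probability measure. Since $o$ is an equidistributed point for every $\nu_j$, the same theorem gives $S_jo\subset\supp(\nu)$ for large $j$. The lower bound on balls forces $\dim\supp(\nu)\le d'$. So the Lie algebra of $S_j$ is the tangent space of $\supp(\nu)$ at $o$ for all large $j$, a contradiction.
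\end{proof}

In particular, $\calH$ is countable. Let $\fe\ne0$ be a subalgebra of $\g$ consisting of ad-nilpotent elements, and let $x=h\Gamma$. The vector space $h^{-1}\fe$ is covered by the countably many Lie algebras of the groups $S_v$, $v\in h^{-1}\fe\setminus\{0\}$. So it is contained in one of them, belonging to a group $S$. This $S$ is the smallest member of $\calH$ whose Lie algebra contains $h^{-1}\fe$, and $\overline{\exp(\fe)x}=hSo$. We put
\[
S(\fe,x)=hSh^{-1}\qquad\text{and}\qquad p(\fe,x)=\pm hp_S.
\]
Both are Borel and $G$-equivariant functions of $(\fe,x)$.

Suppose now that $S\in\calH$ is normal in $G$ and that $\nu$ is an $\exp(\fe)$-invariant probability measure. Then
\begin{equation}\label{eq:ratner}
\text{the restriction of $\nu$ to }\{x:S(\fe,x)=S\}\text{ is $S$-invariant}.
\end{equation}
Indeed, the ergodic components of this restriction are homogeneous by Ratner's measure classification~\cite{R1}. Almost every point has a dense orbit in the support of its component, so these supports are $S$-orbits.

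For $p\in\bigwedge\g$ write $p=p^H+p^+$, where $p^H$ is $H$-fixed and $p^+$ lies in the sum of the non-trivial irreducible subrepresentations. For $x=h\Gamma$ put
\[
\Pi(x)=\{\pm hp_S:S\in\calH\text{ is not normal in }G\}.
\]
By Lemma~\ref{lem:finite}, this set meets every bounded set in finitely many points.

\begin{lemma}\label{lem:normal}
Assume \textup{(E)}. For $m_X$-a.e.\ $x$, the set $\Pi(x)$ contains no $H$-fixed vector.
\end{lemma}
\begin{proof}
The closed set of $H$-fixed vectors in $\Pi(x)$ is a $\G$-invariant Borel function of $x$. By ergodicity it is constant almost everywhere. Suppose that it contains a vector $p$. By countability, there is a non-normal $S\in\calH$ such that $hp_S=\pm p$ for a set of $h$ of positive Haar measure. The stabilizer of the line $\R p$ in $G$ is then open. It contains $G^0$ and $\G$, so it equals $G$. Hence $S$ is normal, a contradiction.
\end{proof}

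\subsection{The Induction}\label{subsec:induction}
\begin{proof}[Proof of Theorem~\textup{\ref{thm:rigidity}}]
We argue by induction on $\dim G$.

\emph{The case of trivial $H$.}
This includes the case $\dim G=0$. The group $\G$ acts by isometries, and $\inj$ is constant along a dense orbit. So $\inj$ is bounded below, and the finite volume space $X$ is compact. The eigenspaces of the Laplacian are finite-dimensional orthogonal representations of $\G$, and they span a dense subspace of $C(X)$.

Let $\phi_n$ be the component of $\lambda_n$ in one such eigenspace, and let $P=\int g\dd\mu(g)$ act on it. Then $(\phi_n)_n$ is bounded and $\phi_n=P\phi_{n+1}$. Hence the $\phi_n$ lie in the spectral subspace of the contraction $P$ belonging to the eigenvalues of modulus one. On this subspace the powers of $P$ accumulate at the identity, so $P$ is an isometry there. Thus $\norm{\phi_n}=\norm{\phi_{n+1}}$. By strict convexity, $g\phi_{n+1}=\phi_n$ for all $g\in\Sigma$, as required.

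\emph{The case of non-trivial $H$.}
By Proposition~\ref{prop:drift} and \eqref{eq:e}, the random variables
\[
S_n=S\bigl(\fe_n(T^nb,x_n),x_n\bigr)\qquad\text{and}\qquad p_n=p\bigl(\fe_n(T^nb,x_n),x_n\bigr)
\]
are defined $\PP$-almost surely, and they satisfy $S_0=g_nS_ng_n^{-1}$ and $p_0=\pm g_np_n$. By \eqref{eq:indep}, the triple $(x_n,S_n,p_n)$ is independent of $(b_1,\dots,b_n)$.

We claim that $S_0$ is almost surely normal in $G$. First, $p_n^H=\pm p_0^H$. Next, for all $\epsilon,M>0$, independence gives
\[
\PP(\norm{p_n^+}>\epsilon)\le\PP(\norm{p_0^+}>M\epsilon)+\sup_w\beta\bigl(\{\norm{g_nw}\le M\norm w\}\bigr),
\]
where $w$ ranges over the non-zero vectors in $\bigwedge\g$ with $w^H=0$. The supremum tends to $0$ by Proposition~\ref{prop:matrices}(iii). So $p_n^+\to0$ in probability.

If the claim is false, there are $R,c'>0$ such that, with probability $2c'$, the group $S_0$ is not normal and $\norm{p_0^H}\le R$. Consider
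\[
Z_\epsilon=\{x\in X:\text{some }p\in\Pi(x)\text{ has }\norm{p^H}\le R\text{ and }\norm{p^+}\le\epsilon\}.
\]
By Lemma~\ref{lem:finite}, these sets are closed and decrease to $Z_0$ as $\epsilon\to0$. For each $\epsilon>0$ we have $\lambda_n(Z_\epsilon)\ge c'$ for all large $n$. Every limit point of the Ces\`aro averages of $(\lambda_n)_n$ therefore gives mass at least $c'$ to $Z_0$. But $m_X(Z_0)=0$ by Lemma~\ref{lem:normal}. This contradicts regularity and proves the claim.

Consequently, almost surely $S_n=S_0$ for all $n$, and $S_0$ is one of the countably many normal members of $\calH$. For each such $S$ with $\PP(S_0=S)>0$, let $\lambda_n^S$ be the law of $x_n$ conditioned on the event $\{S_0=S\}$. Then
\[
\lambda_n=\sum_S\PP(S_0=S)\,\lambda_n^S,
\]
so it suffices to show that $g\lambda^S_{n+1}=\lambda^S_n$ for $g\in\Sigma$.

Since $b_{n+1}$ is independent of $(x_{n+1},S_{n+1})$, the sequence $(\lambda_n^S)_n$ is an entrance law. It is regular, being bounded by a multiple of $(\lambda_n)_n$. Each $\lambda_n^S$ is $S$-invariant, by Lemma~\ref{lem:invariance} and \eqref{eq:ratner}.

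The subgroup $S\Gamma$ is closed, so $G/S\Gamma$ is the quotient of $G/S$ by a lattice. The image of $\mu$ in $G/S$ satisfies (H) and (E), and the image of $(\lambda_n^S)_n$ in $G/S\Gamma$ is a regular entrance law. As $\dim S>0$, the induction hypothesis applies. It shows that $g\lambda_{n+1}^S$ and $\lambda_n^S$ have the same image in $G/S\Gamma$ for every $g\in\Sigma$. Both measures are $S$-invariant, and each fiber of $X\to G/S\Gamma$ carries a unique $S$-invariant probability measure. Hence they are equal.
\end{proof}

\section{Uniform Convergence}\label{sec:uniform}
It remains to apply the rigidity theorem to limit points of the $n$-step distributions. This is done in~\S\ref{subsec:proof}. In~\S\ref{subsec:lyapunov}, we allow the starting point to diverge.

\subsection{Locally Uniform Convergence}\label{subsec:proof}
\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Let $G_Y$ be the stabilizer of $\nu_{x_0}$. The orbits of its open subgroup $\G G_Y^0$ in $Y$ are open, and hence closed. As $\G x_0$ is dense in $Y$, this subgroup acts transitively. We replace $G$ by it and $X$ by $Y$. Hypothesis (H) is preserved, and now (E) holds as well. Proposition~\ref{prop:rotation} provides $\A$, $\omega$ and $\pi$ satisfying (i) and (ii).

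Let $K\subset X^*$ be compact, and let $\mathcal M$ be the weak* closed convex hull of the measures $\mu^{*n}*\delta_x$ with $n\ge0$ and $x\in K$. By Theorem~\ref{thm:BS}(i), it is a tight set of probability measures. As in~\cite{B}, we observe that
\begin{equation}\label{eq:generic}
\nu(X^*)=1\qquad\text{for all }\nu\in\mathcal M.
\end{equation}
Indeed, by Theorem~\ref{thm:BS}(ii), the complement of $X^*$ is a countable union of sets $L_0Y'$, where $L_0\subset L$ is compact and $Y'\ne X$ is an orbit closure. Each $lY'$ with $l\in L$ is a proper closed invariant set, so $LY'$ is disjoint from $K$. The bound $\nu(O)\le\epsilon$ of Theorem~\ref{thm:BS}(iii) passes to the closed convex hull, which proves \eqref{eq:generic}. By \eqref{eq:generic} and Theorem~\ref{thm:BQ}, every stationary $\nu\in\mathcal M$ equals $\int\nu_x\dd\nu(x)=m_X$.

To prove (iii), consider sequences $y_j\in K$ and $n_j\to\infty$. After passing to a subsequence, we may assume that $\pi(y_j)+n_j\omega$ converges to some $t\in\A$, and that the limits
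\[
\lambda_n=\lim_{j\to\infty}\mu^{*(n_j-n)}*\delta_{y_j}\in\mathcal M
\]
exist for all $n\in\Z$. By continuity of $t\mapsto m_t$, it suffices to show that $\lambda_0=m_t$.

We have $\lambda_n=\mu*\lambda_{n+1}$ for all $n$. For each $n_0\in\Z$, the limit points of the Ces\`aro averages of $(\lambda_n)_{n\ge n_0}$ are stationary and lie in $\mathcal M$, so they equal $m_X$. These sequences are thus regular entrance laws. Theorem~\ref{thm:rigidity} gives $g\lambda_{n+1}=\lambda_n$ for all $g\in\Sigma$ and $n\in\Z$. So $\lambda_0$ is invariant under all words in $\Sigma^{\pm1}$ with exponent sum zero, and hence under $\G_0$.

By (i), we have $\pi_*\lambda_0=\delta_t$. Theorem~\ref{thm:BQ} applied to $\mu_0$, together with \eqref{eq:generic} and Proposition~\ref{prop:rotation}, now yields
\[
\lambda_0=\int\nu_x^0\dd\lambda_0(x)=\int m_{\pi(x)}\dd\lambda_0(x)=m_t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:main}}]
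By Theorem~\ref{thm:main}(ii), the equality $\overline{\G_0x_0}=\overline{\G x_0}$ holds exactly when $\A$ is trivial. In that case Theorem~\ref{thm:main}(iii) gives convergence to $\nu_{x_0}$. Otherwise $\omega\ne0$, and the measures $\pi_*(\mu^{*n}*\delta_{x_0})=\delta_{\pi(x_0)+n\omega}$ do not converge. This proves (i).

If $L$ is discrete, then $\A$ is finite by Proposition~\ref{prop:rotation}. If moreover $Y$ is connected, then so is $\A=\pi(Y)$, which is therefore trivial. This proves (ii).

In the setting of (iii), the group $L$ is discrete. The Lie algebra of $G_Y^0$ is $H$-invariant, so $G_Y^0$ is normal in $G$. If it is trivial, then $Y$ is finite. Otherwise its orbits are dense by irreducibility of $\Gamma$ (see \cite[Chapter~V]{Rag}). Then $Y=X$ is connected, and (ii) applies.
\end{proof}

\subsection{Lyapunov Functions}\label{subsec:lyapunov}
For uniquely ergodic walks with a Lyapunov function $V$, Prohaska \cite[Theorem~4.13]{P} proved Ces\`aro convergence uniformly on sublevel sets of $V$ that grow sub-exponentially. Under (H), and in the absence of periodicity, the average can be removed and the growth may be exponential.

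\begin{corollary}\label{cor:lyapunov}
Suppose that every $\G_0$-orbit is dense in $X$. Let $V\colon X\to[0,\infty]$ be a measurable function whose finite sublevel sets are relatively compact. Suppose that $\int V(gx)\dd\mu(g)\le\alpha V(x)+C$ for all $x$, where $0<\alpha<1$ and $C\ge0$. If $\varphi\colon\N\to[1,\infty)$ satisfies $\alpha^n\varphi(n)\to0$, then for every bounded continuous $f$,
\[
\lim_{n\to\infty}\ \sup_{V(x)\le\varphi(n)}\abs*{\int f\dd(\mu^{*n}*\delta_x)-\int f\dd m_X}=0.
\]
\end{corollary}
\begin{proof}
Assume $\abs f\le1$, let $\epsilon>0$, and put $C'=1+C/(1-\alpha)$. Let $K$ be the closure of $\{V\le C'/\epsilon\}$. In Theorem~\ref{thm:main} we have $Y^*=X$, and $\A$ is trivial. So there is $j$ with $\abs{\int f\dd(\mu^{*j}*\delta_y)-\int f\dd m_X}<\epsilon$ for all $y\in K$.

For large $n$ and $V(x)\le\varphi(n)$, we have
\[
\int V\dd(\mu^{*(n-j)}*\delta_x)\le\alpha^{n-j}\varphi(n)+\frac{C}{1-\alpha}\le C'.
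\]
Thus $\mu^{*(n-j)}*\delta_x$ gives mass at least $1-\epsilon$ to $K$. After $j$ further steps, the difference in the statement is at most $3\epsilon$.
\end{proof}

\end{document}
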